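\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[table]{xcolor}
\usepackage{enumitem}
\usepackage[font=small]{caption}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\congest}{$\mathsf{CONGEST}$\xspace}
\newcommand{\local}{$\mathsf{LOCAL}$\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\fC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\definecolor{Gray}{gray}{0.9}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Deterministic Distributed Clustering\\
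with Optimal Diameter in $O(\log^2 n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic \congest algorithm that, in $O(\log^2 n)$ rounds, groups at least half of the nodes of any graph into non-adjacent clusters of strong diameter $O(\log n)$. This diameter is optimal. More generally, all but an $\eps$-fraction of the nodes can be clustered with diameter $O(\log n/\eps)$ in $O(\log^2 n/\eps)$ rounds.

\smallskip
A single run of the underlying process covers every node. It therefore yields an entire network decomposition with $O(\log n)$ colors and weak diameter $O(\log n)$ in $O(\log^2 n)$ \congest rounds. The best previous deterministic \congest construction took $\log^3 n\cdot\poly(\log\log n)$ rounds and had a larger diameter.
\end{abstract}

\section{Introduction}

The subject of this paper is the deterministic distributed construction of \emph{low-diameter clusterings} and of the network decompositions built from them. Sequential ball growing shows that in every $n$-node graph, half of the nodes can be grouped into non-adjacent clusters of diameter $O(\log n)$ \cite{AP90,LS93}. We show how to find such a clustering deterministically, with small messages, in $O(\log^2 n)$ rounds.

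\medskip
Network decompositions were introduced by Awerbuch, Goldberg, Luby, and Plotkin \cite{AGLP89} as a general tool for solving local problems. With randomness, $O(\log^2 n)$ rounds suffice to obtain $O(\log n)$ colors and diameter $O(\log n)$. This was shown by Linial and Saks \cite{LS93} for weak diameter, and by Elkin and Neiman \cite{EN16}, building on Miller, Peng, and Xu \cite{MPX13}, for strong diameter. The first deterministic algorithm with polylogarithmic round complexity is due to Rozho\v{n} and Ghaffari \cite{RG20}. Rozho\v{n} \textcircled{r} Haeupler \textcircled{r} Grunau \cite{RHG22} turned it into a short and direct algorithm that clusters half of the nodes with strong diameter $O(\log^3 n)$ in $O(\log^6 n)$ \congest rounds.

Two more involved algorithms come closer to the randomized bounds. Write $\tO(\cdot)$ to hide $\poly(\log\log n)$ factors. Ghaffari, Grunau, Haeupler, Ilchi, and Rozho\v{n} \cite{GGHIR23} cluster half of the nodes with strong diameter $O(\log n\log\log\log n)$ in $\tO(\log^2 n)$ \congest rounds, and get a network decomposition in $\tO(\log^3 n)$ rounds. Ghaffari and Grunau \cite{GG24} get a decomposition of diameter $O(\log n)$ in $\tO(\log^2 n)$ rounds, using messages of unbounded size.

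In this work, we improve on all three results. Our process lets the head starts of \cite{MPX13} perform derandomized random walks, and every node turns out to be clustered most of the time.

\subsection{Preliminaries: Models, Clusterings, and Decompositions}

\paragraph{\congest and \local}
The network is an undirected, unweighted graph $G=(V,E)$ with $n$ nodes. The nodes have distinct $b$-bit identifiers, where $b=O(\log n)$ is known to all of them. Thus $n\le 2^b$, and by padding we assume $b\ge16$. A \emph{word} consists of $O(b)$ bits. In each synchronous round of the \congest model \cite{Pel00}, a node may send one word to each neighbor. In the \local model \cite{Lin92}, messages may have any length. Neither model restricts local computation. When we run an algorithm on an induced subgraph, we keep the identifiers and the value of $b$.

\paragraph{Clusterings}
We write $d(u,v)$ for the distance in $G$, which is infinite between different components, and extend it to sets by taking the minimum. For $A\subseteq V$, let $\partial A$ be the set of nodes outside $A$ that have a neighbor in $A$.

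\begin{definition}[Clustering]
A clustering is a family of disjoint sets of nodes, called clusters. It is \emph{$s$-separated} if $d(K,K')\ge s$ for all distinct clusters $K,K'$. It has \emph{(strong) diameter} $D$ if $G[K]$ has diameter at most $D$ for every cluster $K$. It has \emph{weak diameter} $D$ if $d(u,v)\le D$ whenever $u$ and $v$ share a cluster.
\end{definition}

So the clusters are non-adjacent exactly when the clustering is $2$-separated.

\begin{definition}[Network Decomposition]
A network decomposition with $C$ colors and strong (weak) diameter $D$ is a partition of $V$ into $C$ color classes, each of which is the union of a $2$-separated clustering of strong (weak) diameter $D$.
\end{definition}

We use one earlier result as a black box.

\begin{theorem}[Source Detection, Lenzen and Peleg \cite{LP13}]
\label{thm:lp}
Let some nodes of an unweighted graph be marked as sources, and let $R,m\in\mathbb N$. There is a deterministic \congest algorithm with $R+m$ rounds after which each node $u$ knows the $m$ lexicographically smallest pairs $(d(u,v),\mathrm{ID}(v))$ over the sources $v$ with $d(u,v)\le R$, or all these pairs if there are fewer than $m$.
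\end{theorem}

\subsection{Comparison with Previous Work}

Table~\ref{table:papers} compares deterministic algorithms with polylogarithmic round complexity.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{||c|c|c|c|c|c||}
\hline
Paper & Model & Diameter & Strong? & Clustering & Decomposition\\
\hline\hline
\cite{RG20} & \congest & $O(\log^3 n)$ & $\times$ & $O(\log^7 n)$ & $O(\log^8 n)$\\ \hline
\cite{GGR21} & \congest & $O(\log^2 n)$ & $\times$ & $O(\log^4 n)$ & $O(\log^5 n)$\\ \hline
\cite{CG21} & \congest & $O(\log^2 n)$ & \checkmark & $O(\log^{10} n)$ & $O(\log^{11} n)$\\ \hline
\cite{REGH22} & \congest & $O(\log^2 n)$ & \checkmark & $O(\log^4 n)$ & $O(\log^5 n)$\\ \hline
\cite{RHG22} & \congest & $O(\log^3 n)$ & \checkmark & $O(\log^6 n)$ & $O(\log^7 n)$\\ \hline
\cite{GGHIR23} & \congest & $O(\log n\log\log\log n)$ & \checkmark & $\tO(\log^2 n)$ & $\tO(\log^3 n)$\\ \hline
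\rowcolor{Gray}
this paper & \congest & $O(\log n)$ & \checkmark & $O(\log^2 n)$ & $O(\log^3 n)$\\ \hline
\rowcolor{Gray}
this paper & \congest & $O(\log n)$ & $\times$ & $O(\log^2 n)$ & $O(\log^2 n)$\\ \hline\hline
\cite{GG24} & \local & $O(\log n)$ & \checkmark & $\tO(\log^2 n)$ & $\tO(\log^2 n)$\\ \hline
\rowcolor{Gray}
this paper & \local & $O(\log n)$ & \checkmark & $O(\log^2 n)$ & $O(\log^2 n)$\\ \hline
\end{tabular}
\caption{The last two columns give the number of rounds for clustering half of the nodes and for computing a network decomposition with $O(\log n)$ colors.}
\label{table:papers}
\end{table}

The first five rows descend from the bit-by-bit growing process of \cite{RG20}, and none of them gets below diameter $O(\log^2 n)$. The algorithms of \cite{GGHIR23,GG24} instead derandomize \cite{MPX13}. The one in \cite{GGHIR23} can also reach diameter $O(\log n)$, but it then clusters only an $\Omega(1/\log\log n)$-fraction of the nodes. The one in \cite{GG24} was recently adapted by Chang and Dolatabadi \cite{CD26} to a different kind of decomposition, again in $\tO(\log^2 n)$ \local rounds.

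To our knowledge, no deterministic \congest algorithm with polylogarithmic round complexity was known to cluster a constant fraction of the nodes with diameter $O(\log n)$. We prove the following.

\begin{theorem}
\label{thm:main}
For every $\eps\in[1/n,1/2]$, there is a deterministic \congest algorithm with $O(\log^2 n/\eps)$ rounds that groups at least $(1-\eps)n$ nodes into non-adjacent clusters of strong diameter $O(\log n/\eps)$. In particular, half of the nodes can be clustered with strong diameter $O(\log n)$ in $O(\log^2 n)$ rounds.
\end{theorem}

A folklore argument shows that diameter $O(\log n)$ is optimal. Take a bounded-degree expander in which any two disjoint sets of at least $n/10$ nodes are adjacent. If non-adjacent clusters of size below $n/10$ covered half of it, we could divide them into two such sets. So some cluster has at least $n/10$ nodes, and hence diameter $\Omega(\log n)$.

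Our construction also gives network decompositions.

\begin{corollary}
\label{cor:main}
A network decomposition with $O(\log n)$ colors can be computed deterministically
\begin{enumerate}[label=(\alph*),noitemsep]
\item with weak diameter $O(\log n)$ in $O(\log^2 n)$ \congest rounds, where each cluster is contained in a tree of depth $O(\log n)$ and the trees of one color are node-disjoint;
\item with strong diameter $O(\log n)$ in $O(\log^2 n)$ \local rounds;
\item with strong diameter $O(\log n)$ in $O(\log^3 n)$ \congest rounds.
\end{enumerate}
\end{corollary}

Part (a) matches the randomized bounds of \cite{LS93}. We leave two gaps to randomized algorithms open. With randomness, half of the nodes can be clustered in expectation in $O(\log n)$ rounds, and the decomposition in (c) takes $O(\log^2 n)$ rounds \cite{MPX13,EN16}. We do not know whether either bound can be achieved deterministically.

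\paragraph{Comparison of our algorithm with \cite{GGHIR23,GG24}}
In the algorithm of \cite{MPX13}, every node $v$ draws an exponentially distributed head start, and $u$ joins the node $v$ that maximizes the head start minus $d(u,v)$. Keeping only the nodes whose best choice beats all others by a fixed margin gives separated clusters of small strong diameter \cite{EN16}.

In \cite{GGHIR23}, the head starts are built in $O(\log n)$ steps, each derandomized with a potential function. Only the final head starts are used, so a node has to survive all steps. Each step may therefore fail for only an $O(1/\log n)$-fraction of the nodes, and this causes the $\log\log n$ factors. The recursion of \cite{GG24} saves time by sharing parts of the head starts between different colors.

\paragraph{Our algorithm}
We also change the head starts gradually and reuse them between colors. However, we output a clustering in \emph{every} step, and being unclustered in one step does a node no lasting harm.

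Suppose first that each head start performs an independent $\pm1$ random walk for $T$ steps. The value of the best choice of $u$ is a convex function of the head starts. Whenever $u$ is unclustered, two of its choices are nearly tied, and a smoothed version of this value drifts upwards by a constant. On the other hand, the value is at most the largest head start, which stays $O(\sqrt{T\log n})$. If $T$ is a large constant times $\log n$, then $u$ can be unclustered in only a small fraction of the steps.

The drift comes from pairs of nodes that move in opposite directions, and we can afford to lose a constant factor in it. A deterministic step therefore only has to cut a constant fraction of a weighted graph while controlling a linear term. This is easy given a defective coloring with $O(1)$ colors. Computing that coloring from scratch in every step would cost an extra factor of $\log^* n$. We avoid this factor by maintaining the coloring as the weights slowly change.

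Several tools come from earlier work. The potential is a pessimistic estimator \cite{Rag88}. The recoloring with polynomials is due to Linial \cite{Lin92} and Kuhn \cite{Kuh09}. Its weighted form and its use for finding cuts are due to Kawarabayashi and Schwartzman \cite{KS18}, and it also underlies local rounding \cite{GK21,FGGKR23}. In Section~\ref{sec:single}, we use a weak-diameter clustering to coordinate a strong-diameter one as in \cite{CG21,REGH22}, and we grow well-separated clusters to cover more nodes as in \cite{GGHIR23}.

\section{Covering Algorithm}
\label{sec:cover}

This section proves the following theorem, from which Section~\ref{sec:single} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\begin{theorem}[Covering Theorem]
\label{thm:cover}
Let $G$ be a graph with distinct $b$-bit identifiers and let $1\le s\le 2^{O(b)}$ be an integer. There is a deterministic \congest algorithm with $O(sb^2)$ rounds that computes clusterings $\fC_0,\dots,\fC_{T-1}$, where $2b<T=O(b)$, such that
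\begin{enumerate}[noitemsep]
\item each $\fC_t$ is $s$-separated,
\item each cluster $K$ comes with a rooted spanning tree of $G[K]$ of depth $O(sb)$, and
\item every node is clustered in at least $T/2$ of the clusterings.
\end{enumerate}
\end{theorem}

We make no attempt to optimize constants. Set
\[
\beta=\frac1{2000},\qquad T=\frac b{\beta^2}.
\]
The algorithm has steps $t=0,\dots,T-1$. Each node $v$ holds an integer \emph{head start} $h_t(v)$, with $h_0(v)=0$. In step $t$ it chooses a \emph{sign} $x_t(v)\in\{-1,+1\}$ and sets $h_{t+1}(v)=h_t(v)+x_t(v)$. In particular, $|h_t(v)|\le T$.

For $u$ and $v$ in the same component, define the \emph{score} and the \emph{level} of $v$ at $u$ by
\[
f_t(u,v)=s\cdot h_t(v)-d(u,v),\qquad \ell_t(u,v)=\lfloor f_t(u,v)/s\rfloor .
\]
Note that $\ell_t(u,v)\le h_t(v)$ and $\ell_{t+1}(u,v)=\ell_t(u,v)+x_t(v)$.

\begin{definition}[The clustering $\fC_t$]
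A node $v$ in the component of $u$ \emph{wins} $u$ at time $t$ if $f_t(u,v)\ge f_t(u,v')+s$ for every other node $v'$ of that component. Every $v$ that wins some node contributes one cluster to $\fC_t$, consisting of all nodes that it wins.
\end{definition}

Let $a_t(u)$ be the number of clusterings among $\fC_0,\dots,\fC_{t-1}$ in which $u$ is unclustered.

\paragraph{Construction invariants}
We will choose the signs so that the following holds for all $t\in\{0,\dots,T\}$.
\begin{enumerate}[label=\Roman*.]
\item Separation Invariant: $\fC_t$ is $s$-separated, and each of its clusters has a spanning tree of depth at most $2sT$.
\item Head Start Invariant: $h_t(v)\le 4b/\beta$ for every node $v$.
\item Coverage Invariant: $a_t(u)\le 72\,\bigl(\max_v h_t(v)+5b/\beta\bigr)$ for every node $u$.
\end{enumerate}
Invariant (I) gives the first two properties in Theorem~\ref{thm:cover}. Invariants (II) and (III) give $a_T(u)\le 648\,b/\beta=648\,\beta T<T/2$, which is the third. Section~\ref{sec:phase} describes how the signs are chosen. Section~\ref{sec:analysis} proves the invariants and bounds the number of rounds.

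\subsection{Outline of One Phase}
\label{sec:phase}

Let $J=2^\lambda$ be the largest power of two with $16^J\le b$, and let $m=4^J$. Then
\begin{equation}
\label{eq:params}
m\ge4,\qquad m^2\le b<2^{8J}.
\end{equation}
A new \emph{phase} starts at every time divisible by $J$.

\paragraph{Lists and weights}
At the start of a phase, each node $u$ orders the nodes of its component by decreasing score at $u$, breaking ties by increasing identifier. Its \emph{list} consists of the first $m$ of them, or all of them if there are fewer. The list stays fixed during the phase. We write $L_t(u)$ for the list in force at time $t$. For $0\le t\le T$, define
\[
S_t(u)=\sum_{v\in L_t(u)}2^{\ell_t(u,v)},\qquad
p_t(u,v)=\frac{2^{\ell_t(u,v)}}{S_t(u)}\quad\text{for }v\in L_t(u),
\]
\[
w_t(u)=\exp\Bigl(\beta\Bigl(\frac{a_t(u)}{72}-\log_2S_t(u)\Bigr)\Bigr),\qquad
z_t(v)=\exp\bigl(\beta h_t(v)\bigr).
\]
Our aim is to control the potential
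\[
\Psi_t=\sum_{u\in V}w_t(u)+\sum_{v\in V}z_t(v).
\]

The \emph{conflict graph} of the phase is a multigraph on $V$. For every node $u$ and every unordered pair of distinct $v,v'\in L_t(u)$, it has one edge $e$ between $v$ and $v'$, which we say is \emph{owned} by $u$. We denote its edge set by $M$. The \emph{weight} of this edge $e$ and the \emph{price} of a node $v$ at time $t$ are
\[
\omega_t(e)=\bigl\lceil w_t(u)\,p_t(u,v)\,p_t(u,v')\bigr\rceil,\qquad
c_t(v)=z_t(v)-\sum_{u:\,v\in L_t(u)}\bigl\lceil w_t(u)\,p_t(u,v)\bigr\rceil .
\]
We round so that only integers have to be sent. For $F\subseteq M$, let $\omega_t(F)=\sum_{e\in F}\omega_t(e)$.

\paragraph{Recoloring}
We use the following subroutine. Let $q\le m^9$ be a power of two, and suppose that each node $v$ holds a polynomial $P_v$ of degree at most $\delta$ over the field $\mathbb F_q$. For $y\in\mathbb F_q$, let $\cost_v(y)$ be the total current weight of the conflict edges that join $v$ to nodes $v'$ with $P_{v'}\ne P_v$ and $P_{v'}(y)=P_v(y)$.

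Node $v$ starts with all of $\mathbb F_q$ as candidates, in a fixed order. While there are $N>1$ candidates, it splits them into $\min\{m,N\}$ intervals of equal size and keeps an interval of smallest total cost. After at most nine iterations, one element $y_v$ remains. The new color of $v$ is $(y_v,P_v(y_v))$, so there are $q^2$ possible colors.

\paragraph{One step}
For $0\le i\le\lambda$, let $q_i=2^{18\cdot2^i}$, and note that $q_i\le q_\lambda=m^9$. During the phase we maintain colorings $\chi_0,\dots,\chi_\lambda$ of $V$, not necessarily proper, where $\chi_i$ has $q_i^2$ colors. We let $\chi_{\lambda+1}$ be the coloring by identifiers.

To \emph{refresh} $\chi_i$, we read the colors of $\chi_{i+1}$ as distinct polynomials over $\mathbb F_{q_i}$ and apply the recoloring subroutine. For $i=\lambda$, the coefficients are the bits of the identifier, so the degree is at most $\delta_\lambda=b$. For $i<\lambda$, there are $q_{i+1}^2=q_i^4$ colors, and we identify them with the polynomials of degree at most $\delta_i=3$.

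Step $t$ now consists of three parts.
\begin{enumerate}
\item Compute and output $\fC_t$.
\item For $i=\lambda,\lambda-1,\dots,0$ in this order, refresh $\chi_i$ if $2^i$ divides $t$.
\item Go through the $q_0^2=O(1)$ colors of $\chi_0$ in order. Each node $v$ of the current color chooses the sign $x_t(v)$ that minimizes
\begin{equation}
\label{eq:greedy}
c_t(v)\,x_t(v)-\tfrac13\,\omega_t\bigl(\{\text{edges from $v$ to nodes of earlier color and opposite sign}\}\bigr).
\end{equation}
\end{enumerate}
All colorings are refreshed in the first step of a phase, so the algorithm is fully specified.

\subsection{Analysis}
\label{sec:analysis}

\begin{claim}[Separation Claim]
\label{claim:separation}
If $v$ wins $u$ at time $t$, then $d(u,v)\le2sT$ and $v$ wins every node on every shortest path from $u$ to $v$. Nodes with different winners have distance at least $s$. In particular, Invariant (I) holds.
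\end{claim}
\begin{proof}
From $f_t(u,v)\ge f_t(u,u)$ we get $d(u,v)\le s(h_t(v)-h_t(u))\le2sT$. If we move from $u$ one hop closer to $v$, the score of $v$ grows by one and every other score grows by at most one. So $v$ also wins the new node, and by induction the whole path.

Now let $v$ win $u$ and let $v'\ne v$ win $u'$, all in one component. Adding the two winning inequalities gives
\[
2s\le\bigl(f_t(u,v)-f_t(u',v)\bigr)+\bigl(f_t(u',v')-f_t(u,v')\bigr)\le2d(u,u').\qedhere
\]
\end{proof}

Next, we show that an unclustered node $u$ owns conflict edges of total weight at least $w_t(u)/6$, even though its list may be out of date.

\begin{claim}[Conflict Claim]
\label{claim:conflict}
If $u$ is unclustered in $\fC_t$, then $\sum p_t(u,v)\,p_t(u,v')\ge1/6$, where the sum is over the unordered pairs of distinct $v,v'\in L_t(u)$.
\end{claim}
\begin{proof}
Let $v$ be a member of $L_t(u)$ with the largest score at time $t$. It also maximizes $p_t(u,\cdot)$. The sum in the claim equals $\frac12\bigl(1-\sum_{v'}p_t(u,v')^2\bigr)\ge\frac12\bigl(1-p_t(u,v)\bigr)$, so it suffices to prove $p_t(u,v)\le2/3$.

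As $v$ does not win $u$, some $v'\ne v$ has $f_t(u,v')>f_t(u,v)-s$, and hence $\ell_t(u,v')\ge\ell_t(u,v)-1$. If $v'\in L_t(u)$, then $p_t(u,v')\ge p_t(u,v)/2$ and we are done.

Otherwise the list has $m$ members, and at the start of the phase each of them had at least the level of $v'$. At most $J-1$ steps have passed since then. So every $v''\in L_t(u)$ satisfies
\[
\ell_t(u,v'')\ge\ell_t(u,v')-2(J-1)\ge\ell_t(u,v)-2J+1,
\]
that is, $p_t(u,v'')\ge\frac2m\,p_t(u,v)$. Summing over the $m-1\ge m/2$ members other than $v$ gives $1-p_t(u,v)\ge p_t(u,v)$.
\end{proof}

\begin{claim}[Coloring Claim]
\label{claim:coloring}
After the refreshes of step $t$, the conflict edges that are monochromatic under $\chi_0$ have total weight at most $\omega_t(M)/2$.
\end{claim}
\begin{proof}
Assume $M\neq\emptyset$, and call $\omega_t(F)/\omega_t(M)$ the \emph{share} of $F\subseteq M$ at time $t$. Let $F_i$ be the set of edges that are monochromatic under $\chi_i$ but not under $\chi_{i+1}$. No edge is monochromatic under $\chi_{\lambda+1}$, so it suffices to bound the shares of $F_0,\dots,F_\lambda$.

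First consider $F_i$ right after a refresh of $\chi_i$. Two distinct polynomials of degree at most $\delta_i$ agree in at most $\delta_i$ points. Hence the average of $\cost_v$ over $\mathbb F_{q_i}$ is at most $\delta_i/q_i$ times the total weight of the edges at $v$. The average cost of the candidates never increases during the search, so the same bound holds for $\cost_v(y_v)$. An edge of $F_i$ between $v$ and $v'$ is counted in both $\cost_v(y_v)$ and $\cost_{v'}(y_{v'})$. Summing over all nodes shows that $F_i$ has share at most $\delta_i/q_i$.

Next we bound how fast a share can grow. Between consecutive times of one phase, $2^{\ell_t(u,v)}$ and $S_t(u)$ change by factors in $[1/2,2]$. So $p_t(u,v)$ changes by a factor in $[1/4,4]$, and $w_t(u)$ changes by a factor in $[e^{-2\beta},e^{2\beta}]\subseteq[1/2,2]$. Since $\lceil32\xi\rceil\le32\lceil\xi\rceil$, each edge weight changes by a factor in $[1/32,32]$. The share of a fixed set therefore grows by a factor of at most $2^{10}$ per step.

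Every refresh of $\chi_{i+1}$ is followed by a refresh of $\chi_i$ in the same step. Thus $F_i$ has not changed since the last refresh of $\chi_i$, which took place in the current phase and at most $2^i-1$ steps ago. The shares at time $t$ therefore sum to at most
\[
\sum_{i=0}^{\lambda}2^{10(2^i-1)}\,\frac{\delta_i}{q_i}
=2^{-10}\Bigl(b\,2^{-8J}+\sum_{i<\lambda}3\cdot2^{-8\cdot2^i}\Bigr)\le2^{-9},
\]
where we used \eqref{eq:params}.
\end{proof}

Let $\cut_t\subseteq M$ be the set of conflict edges whose endpoints choose opposite signs in step $t$.

\begin{claim}[Sign Claim]
\label{claim:sign}
We have $\sum_vc_t(v)\,x_t(v)-\frac13\,\omega_t(\cut_t)\le-\frac1{12}\,\omega_t(M)$.
\end{claim}
\begin{proof}
Let $M_v$ be the set of edges from $v$ to nodes of earlier color. The average of \eqref{eq:greedy} over the two signs is $-\omega_t(M_v)/6$, so the chosen sign achieves at most this value. The sets $M_v$ partition the edges that are not monochromatic under $\chi_0$. By Claim~\ref{claim:coloring}, the sum of \eqref{eq:greedy} over all $v$ is thus at most $-\omega_t(M)/12$. The left-hand side of the claim is at most this sum, because it also subtracts the monochromatic edges of $\cut_t$.
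\end{proof}

\begin{claim}[Potential Claim]
\label{claim:potential}
We have $\Psi_t\le e^{4b}$ for all $t\le T$. In particular, Invariants (II) and (III) hold.
\end{claim}
\begin{proof}
Fix $t<T$ and a node $u$. Let $\rho$ be the sum of $p_t(u,v)$ over the $v\in L_t(u)$ with $x_t(v)=+1$, and set
\[
\mu(u)=\sum_{v\in L_t(u)}p_t(u,v)\,x_t(v)=2\rho-1,\qquad\kappa(u)=\rho(1-\rho),
\]
\[
g(u)=\log_2\sum_{v\in L_t(u)}p_t(u,v)\,2^{x_t(v)}=\log_2(1+3\rho)-1\in[-1,1].
\]
The function $\log_2(1+3\rho)-2\rho-\rho(1-\rho)/3$ vanishes at $0$ and $1$. Its second derivative on $[0,1]$ is at most $-\frac9{16\ln2}+\frac23<0$, so it is nonnegative there. This is the drift that we need:
\begin{equation}
\label{eq:drift}
g(u)\ge\mu(u)+\kappa(u)/3.
\end{equation}

We have $\log_2S_{t+1}(u)\ge\log_2S_t(u)+g(u)$. Indeed, equality holds within a phase, and replacing the list by equally many nodes of highest score cannot decrease $S_{t+1}(u)$. Let $\iota(u)=1$ if $u$ is unclustered in $\fC_t$, and $\iota(u)=0$ otherwise. We use $e^\xi\le1+\xi+\xi^2$ for $|\xi|\le1$, together with $(\iota(u)/72-g(u))^2\le2$ and \eqref{eq:drift}, to get
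\begin{align*}
w_{t+1}(u)&\le w_t(u)\,e^{\beta(\iota(u)/72-g(u))}
\le w_t(u)\Bigl(1+2\beta^2+\beta\Bigl(\frac{\iota(u)}{72}-\mu(u)-\frac{\kappa(u)}3\Bigr)\Bigr),\\
z_{t+1}(v)&\le z_t(v)\bigl(1+2\beta^2+\beta x_t(v)\bigr).
\end{align*}
Let $W=\sum_u\iota(u)w_t(u)$. Summing over all nodes gives $\Psi_{t+1}\le(1+2\beta^2)\Psi_t+\beta\Gamma$, where
\[
\Gamma=\frac W{72}+\sum_vz_t(v)\,x_t(v)-\sum_uw_t(u)\,\mu(u)-\frac13\sum_uw_t(u)\,\kappa(u).
\]
Apart from rounding, the two middle terms equal $\sum_vc_t(v)x_t(v)$, and $w_t(u)\kappa(u)$ is the weight of the edges of $\cut_t$ owned by $u$. There are at most $nm+n\binom m2\le nm^2\le nb$ rounded quantities, each off by less than one. Claim~\ref{claim:conflict} gives $\omega_t(M)\ge W/6$. Together with Claim~\ref{claim:sign}, we obtain
\[
\Gamma\le\frac W{72}+\sum_vc_t(v)\,x_t(v)-\frac{\omega_t(\cut_t)}3+nb
\le\frac W{72}-\frac{\omega_t(M)}{12}+nb\le nb.
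\]

At time $0$, each node is first in its own list, with level $0$. So $S_0(u)\ge1$ and $\Psi_0\le2n$. Using $n\le2^b$ and $b\ge16$, we conclude that for all $t\le T$,
\[
\Psi_t\le(2n+\beta nbT)\,e^{2\beta^2T}=n\,(2+2000\,b^2)\,e^{2b}\le e^{4b}.
\]
Invariant (II) is the inequality $z_t(v)\le e^{4b}$. The inequality $w_t(u)\le e^{4b}$ says that $a_t(u)/72\le4b/\beta+\log_2S_t(u)$. Since $\log_2S_t(u)\le\log_2m+\max_vh_t(v)$ and $\log_2m\le b/\beta$, Invariant (III) follows.
\end{proof}

It remains to implement the algorithm with small messages. An \emph{exchange} is the following operation. First, each node $v$ sends one word to all nodes $u$ with $v\in L_t(u)$. Then each $u$ prepares, for each $v\in L_t(u)$, a vector of $m$ integers with $O(b)$ bits each. Finally, each $v$ learns the sum of the vectors prepared for it.

\begin{claim}[Communication Claim]
\label{claim:communication}
Each of the following takes $O(sb)$ \congest rounds: computing the lists of a phase with their scores, computing $\fC_t$ with its spanning trees, and performing one exchange.
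\end{claim}
\begin{proof}
Fix a time $t$. Let each node $v$ simulate a path of $s(T-h_t(v))$ edges attached to it, whose far end is a source labeled with the identifier of $v$. The distance from $u$ to this source is
\[
\alpha(u,v)=sT-f_t(u,v)\ge0.
\]
The ball of radius $m$ around $u$ in $G$ contains at least $m$ nodes or the whole component. Hence the $m$ nodes of highest score at $u$ all have $\alpha(u,v)\le2sT+m$. By Theorem~\ref{thm:lp}, $u$ learns them and their scores in $O(sb)$ rounds. As $m\ge2$, it also learns whether some $v$ wins it. If so, and if $v\neq u$, it takes as its parent a neighbor $u'$ that is won by $v$ and has $\alpha(u',v)=\alpha(u,v)-1$. Such a neighbor exists by Claim~\ref{claim:separation}. This proves the first two statements.

For exchanges, let $\alpha$ refer to the start of the phase, and let $r(u,v)\ge1$ be the position of $v$ in the order of $u$ at that time. Suppose that $v\in L_t(u)$ and that $u'$ is a neighbor of $u$ closer to $v$. Then $\alpha(u,v)=\alpha(u',v)+1$, while $\alpha(u,v')\le\alpha(u',v')+1$ for all $v'$. So every node that precedes $v$ at $u'$ also precedes it at $u$. It follows that $r(u',v)\le r(u,v)$ and $v\in L_t(u')$.

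At the start of the phase, neighbors send each other their lists. Each $u$ then chooses and notifies one such parent $u'$ for each $v\in L_t(u)\setminus\{u\}$. This takes $O(m)$ rounds. Afterwards, the nodes whose lists contain $v$, if there are any, form a tree rooted at $v$.

To use all these trees at once, define for $v\in L_t(u)$ and $1\le j\le m$ the slot
\[
\sigma(u,v,j)=\alpha(u,v)+m\cdot r(u,v)+j .
\]
All slots lie between $1$ and $\Lambda=2sT+m^2+2m=O(sb)$. The slots of a fixed node $u$ are distinct, because $\alpha(u,v)$ is nondecreasing in $r(u,v)$. Moreover, $\sigma(u',v,j)<\sigma(u,v,j)$ if $u'$ is the parent of $u$ in the tree of $v$.

In the first half of the exchange, $u$ forwards the word of $v$ to its children in round $\sigma(u,v,1)$. In the second half, $u$ sends the $j$-th coordinate of its subtree sum for $v$ to its parent in round $\Lambda+1-\sigma(u,v,j)$. In both halves, every value arrives before it is needed, and each node sends at most one word per edge and round.
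\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Claims~\ref{claim:separation} and~\ref{claim:potential} establish the invariants, so only the round complexity is left.

Each node $u$ keeps track of $a_t(u)$ and of the levels, colors, and signs of its list members. It can thus compute the weights of the edges it owns and its contributions to the prices. By Claim~\ref{claim:potential}, these integers are at most $2^{O(b)}$, and so are all sums of them that we use.

One iteration of the search in a refresh is one exchange: $v$ announces its polynomial and its current interval, and it receives the total costs of at most $m$ subintervals. One more exchange announces the new colors. Computing the prices takes one exchange. Choosing and announcing the signs takes two exchanges per color of $\chi_0$.

A phase contains at most $\sum_iJ/2^i\le2J$ refreshes. In total, the algorithm therefore performs $O(T)$ of the operations in Claim~\ref{claim:communication}, which takes $O(T\cdot sb)=O(sb^2)$ rounds.
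\end{proof}

\section{Clustering Algorithm}
\label{sec:single}

One of the clusterings from Theorem~\ref{thm:cover} covers half of the nodes, but distant nodes cannot agree on which one to use. We therefore apply the theorem twice. The first run cuts the graph into pieces of small weak diameter. Each piece then selects its own best clustering from the second run.

\begin{claim}[Carving Claim]
\label{claim:carving}
Let $G$ be an $n$-node graph with distinct $b$-bit identifiers and let $16\le k\le2^{O(b)}$ be an integer. In $O(kb^2)$ \congest rounds, we can deterministically find a set $A$ with $|A|\ge n/4$ and $|\partial A|\le9n/k$ such that each component of $G[A]$ has diameter $O(kb)$.
\end{claim}
\begin{proof}
Apply Theorem~\ref{thm:cover} with $s=2k+1$. For a cluster $K$, let $K^j$ be the set of nodes at distance exactly $j$ from $K$, and let $B(K)=K^0\cup\dots\cup K^k$. For each $t$, the sets $B(K)$ with $K\in\fC_t$ are disjoint. A breadth-first search extends the tree of $K$ to a spanning tree of $B(K)$ of depth $O(kb)$.

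\paragraph{Forming the pieces}
Start with $U=V$ and go through $t=0,\dots,T-1$. Each $K\in\fC_t$ finds an index $j\in\{1,\dots,k\}$ that minimizes $|K^j\cap U|$. It \emph{accepts} if
\[
|K^j\cap U|\le\frac8k\,|K\cap U|.
\]
In that case, $(K^0\cup\dots\cup K^{j-1})\cap U$ becomes a \emph{piece}, the nodes of $K^j\cap U$ are \emph{discarded}, and both sets are removed from $U$.

Once a piece is formed, none of its neighbors is in $U$. Hence it is not adjacent to any later piece. It is not adjacent to another piece with the same $t$ either, since its neighbors lie in $B(K)$. So every node outside a piece that has a neighbor in it is discarded.

Let $P$ be the union of the pieces. By the acceptance rule, at most $8|P|/k$ nodes are discarded. A cluster that does not accept has $|K\cap U|<\frac k8|K^j\cap U|\le|B(K)|/8$, and a cluster that accepts keeps no node in $U$. Thus each $\fC_t$ clusters at most $n/8$ nodes of the final set $U$. Each of these nodes is clustered at least $T/2$ times, so in the end $|U|\le n/4$. This gives $(1+8/k)|P|\ge3n/4$, and so $|P|\ge n/2$.

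\paragraph{Clustering the pieces}
Apply Theorem~\ref{thm:cover} to $G[P]$, again with $s=2k+1$. Every new cluster is connected in $G[P]$ and thus lies in one piece. By averaging, each piece $X$ can select one of the $T$ new clusterings that covers at least half of $X$. Let $Y\subseteq X$ be the covered part. The piece then selects $j\in\{1,\dots,k\}$ such that at most $|X|/k$ of its nodes have distance exactly $j$ from $Y$ in $G[X]$. The nodes at distance less than $j$ from $Y$ in $G[X]$ join $A$.

We get $|A|\ge|P|/2\ge n/4$. Each node of $\partial A$ is discarded or lies in a selected layer, so $|\partial A|\le8n/k+n/k$. The selected clusters in a piece $X$ are $(2k+1)$-separated in $G[X]$ and have grown by at most $k-1$ hops. The grown clusters are therefore the components of $G[A]$, and they have diameter $O(kb)$.

\paragraph{Round complexity}
Each decision of a cluster $K$, or of the piece that it formed, requires summing a vector of at most $T+k$ counters over the tree of $B(K)$ and broadcasting the outcome. With pipelining, this takes $O(kb+T+k)=O(kb)$ rounds. Trees with the same $t$ are disjoint and work in parallel. We handle the $T$ values of $t$ one after another, in $O(kb^2)$ rounds overall. The two applications of Theorem~\ref{thm:cover} take $O(kb^2)$ rounds as well.
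\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_0=G$. For $i=0,1,\dots$, as long as $(3/4)^i>\eps/2$, apply Claim~\ref{claim:carving} to $G_i$ with
\[
k_i=\Bigl\lceil\frac{126}\eps\Bigl(\frac78\Bigr)^i\Bigr\rceil\ge63.
\]
Let $A_i$ be the resulting set and $\partial A_i$ its boundary in $G_i$. Output the components of $G[A_i]$ as clusters, and obtain $G_{i+1}$ from $G_i$ by deleting $A_i\cup\partial A_i$.

The clusters are pairwise non-adjacent and have diameter $O(b/\eps)$. The graph $G_i$ has at most $(3/4)^in$ nodes, so at most $\eps n/2$ nodes remain at the end. The number of other unclustered nodes is
\[
\sum_i|\partial A_i|\le\sum_{i\ge0}\frac{9\eps n}{126}\Bigl(\frac67\Bigr)^i=\frac{\eps n}2.
\]
The number of rounds is $\sum_iO(k_ib^2)=O(b^2/\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), apply Theorem~\ref{thm:cover} with $s=2$ and color each node by the first $t$ at which it is clustered. For each $K\in\fC_t$, the nodes of $K$ with color $t$ form one cluster, which uses the tree of $K$.

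For (b), start from the same clusterings and give every node mass $1$. We keep the total mass of the uncolored nodes at most $n$. For $t=0,\dots,T-1$, each $K\in\fC_t$ gathers the subgraph induced by its uncolored nodes in $O(b)$ \local rounds. It then repeats the following until this subgraph is empty. Grow a ball around any node until the next layer has at most the mass of the ball. Give the ball color $t$, double the masses in that layer, and remove the ball and the layer from the subgraph.

The total mass of the uncolored nodes never increases. The mass of a ball more than doubles with each hop of growth, so its radius is at most $\log_2n$. Balls of one color are non-adjacent, because the layers are removed and $\fC_t$ is $2$-separated. A node that is never colored would be doubled at least $T/2>b\ge\log_2n$ times, which is impossible. The number of rounds is $O(Tb)=O(b^2)$.

For (c), apply Theorem~\ref{thm:main} with $\eps=1/2$ to the uncolored nodes $b+1$ times, using a new color each time.
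\end{proof}

\end{document}
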